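# The best constant in the non-commutative square function inequality for large p

Claude

*Autonomous unpublished manuscript*

**Abstract.** Pisier and Xu proved that, for $p\ge2$, the square functions of a non-commutative martingale are bounded in $L^p$ by a constant times the norm of the martingale. The best constant is known to be of order $p$. We show that it equals $1/\sin(\pi/p)$ for every real $p\ge30$, and we obtain the inequality with a remainder term. The same formula is false for $p=3$ and $p=4$.

**Plan.**

0. Introduction
1. Preliminaries
2. The main result
3. Examples

## 0. Introduction

Much of classical martingale theory has been carried over to von Neumann algebras, starting with the Burkholder–Gundy inequalities of Pisier and Xu [PX]. The constants often behave differently from the classical ones, and few of them are known exactly. In this paper we compute one of the two constants in the theorem of Pisier and Xu, for all large $p$.

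Let $x=(x_n)$ be a martingale in a non-commutative $L^p$-space, with differences $dx_n$, and put
$$S_C(x)=\Big(\sum dx_n^*dx_n\Big)^{1/2},\qquad S_R(x)=\Big(\sum dx_ndx_n^*\Big)^{1/2}.$$
For $2\le p<\infty$ let $\|x\|_{\mathcal H^p}=\max\{\|S_C(x)\|_p,\|S_R(x)\|_p\}$. In this range, Theorem 2.1 of [PX] asserts that
$$\alpha_p^{-1}\|x\|_{\mathcal H^p}\le\|x\|_p\le\beta_p\|x\|_{\mathcal H^p}.\tag{0.1}$$
From now on $\alpha_p$ denotes the smallest constant valid for all algebras and all filtrations.

The constants obtained in [PX] grow exponentially. The work of Randrianantoanina [Ra] and of Junge and Xu [JX] shows that the true order of $\alpha_p$ is $p$; see [JOW] for a good-$\lambda$ proof. For commutative martingales the order is only $\sqrt p$ [Bu1]. More recently, Sukochev and Zhou [SZ] found the best constant in the dual Doob inequality for exponents in $[1,2]$, and derived from it an explicit bound on $\alpha_p$ for $2<p\le4$. The optimal order in the related Burkholder inequality was found in [JOWZ]. To our knowledge, neither the value of $\alpha_p$ for any $p>2$ nor the limit of $\alpha_p/p$ has been determined.

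We prove that
$$\alpha_p=\frac1{\sin(\pi/p)}\qquad\text{for all }30\le p<\infty.\tag{0.2}$$
In particular $\alpha_p/p\to1/\pi$.

The number in (0.2) is the norm of the Riesz projection on $L^p(\mathbb T)$ ([GK], [HV]). Long [L] recently showed that it is also the norm of the triangular projection on the Schatten class $S_p$. Junge and Xu [JX] had observed that the triangular projection is controlled by the square function of one particular filtration of matrices. Thus (0.2) says that this filtration is extremal among all filtrations.

Some restriction on $p$ is necessary, since the formula fails for $p=3$ and $p=4$ (section 3). The number 30 comes from our estimates and is not claimed to be optimal. We do not determine $\alpha_p$ for $2<p<30$, and we prove nothing about $\beta_p$.

The proof follows Burkholder's scheme [Bu2]. We construct a function $U$ which dominates the quantity to be estimated, and whose growth along a martingale can be controlled step by step. Here $U$ is the value of a variational problem for the determinant of a quadratic pencil. Its main argument is the Gram matrix $(dx_j\,dx_k^*)_{j,k}$, which acquires one row and one column at each step. The main difficulty comes from differences that are neither small nor symmetric. They produce two error terms, which can be absorbed when $p$ is large.

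Several ingredients have known sources. The duality between log-determinants and entropy is that of Burg's maximum entropy method (see [G] for matrices). The sine enters through a trigonometric inequality going back to Pichorides [P] and Verbitsky [V]. Determinants and logarithmic rearrangements are also the tools of [L], which treats subdiagonal algebras.

Section 1 sets up the variational problem, and section 2 proves the upper bound in (0.2). Section 3 contains the example which gives the lower bound, and the counterexample for small $p$.

## 1. Preliminaries

Throughout, $\mathcal M$ is a von Neumann algebra with a normal faithful tracial state $\tau$, and $(\mathcal M_n)_{n\ge0}$ is an increasing sequence of von Neumann subalgebras, with conditional expectations $\mathcal E_n$. For a martingale $x$ we set $x_{-1}=0$, $dx_n=x_n-x_{n-1}$ and $\|x\|_p=\sup_n\|x_n\|_p$.

We also write $\tau$ for the unnormalized trace on $M_k(\mathcal M)$. A *column over* a subalgebra $\mathcal N$ is a $k\times1$ matrix with entries in $\mathcal N$. Operators are bounded unless otherwise stated, and $\|\cdot\|$ is the operator norm.

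We use the following standard facts. The Fuglede–Kadison determinant is multiplicative [FuK]. Hence, for positive invertible $H$ and $P$,
$$\tau\log H\le\tau(PH-1-\log P),\tag{1.1}$$
with equality when $P=H^{-1}$.

For $a\ge0$ let $a^\downarrow$ be its generalized singular value function. If $a,b\ge0$, then $(a+b)^\downarrow$ is majorized by $a^\downarrow+b^\downarrow$ [FK], so
$$\tau\log(1+a+b)\ge\int_0^{\tau(1)}\log\big(1+a^\downarrow(y)+b^\downarrow(y)\big)\,dy.\tag{1.2}$$
For $a,b\ge0$ and $r\ge2$ we have
$$\|a^{1/2}b^{1/2}\|_r^r\le\tau(a^{r/2}b^{r/2}),\qquad\|a-b\|_r^r\le\|a^{r/2}-b^{r/2}\|_2^2.\tag{1.3}$$
These are the Araki–Lieb–Thirring inequality [K] and the Birman–Koplienko–Solomyak inequality (see [Ri] for von Neumann algebras).

Finally, let $\Gamma$ be self-adjoint, and let $e_\pm$ be the supports of $\Gamma_\pm$. If $a$ maximizes $\tau(\Gamma a)$ over $0\le a\le R$, then
$$ae_+=Re_+,\qquad ae_-=0.\tag{1.4}$$
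This follows from $R\tau(\Gamma_+)-\tau(\Gamma a)=\tau(\Gamma_+(R-a))+\tau(\Gamma_-a)$.

Now fix $p>4$ and put
$$r=\frac p2,\qquad\sigma=\frac1{r-1},\qquad q=1+\sigma,$$
$$s=\sin\frac\pi p,\qquad\kappa=\tan\frac\pi p,\qquad K=\frac\kappa r\cos^r\frac\pi p.$$
Then $0<\sigma<1$, and $q$ is conjugate to $r$. On $(0,\infty)$ consider the measure
$$d\nu(\lambda)=c\lambda^{\sigma-1}d\lambda,\qquad c=\frac{\sin\pi\sigma}\pi\le\sigma.$$
For $\mu>0$ and $t=\mu/(\lambda+\mu)$ we have
$$\int t\,d\nu=\mu^\sigma,\qquad\int t(1-t)\,d\nu=\sigma\mu^\sigma,\qquad\int\Big[\lambda\log\Big(1+\frac\mu\lambda\Big)-\mu\Big]d\nu=-\frac{\mu^q}q.\tag{1.5}$$
The first formula is classical, and the others follow by differentiating and integrating in $\mu$. They extend analytically to $\operatorname{Re}\mu>0$. For $a,b>0$ we also have
$$\int_0^\infty\lambda^{a-1}t^{a+b}\,d\lambda=B(a,b)\mu^a,\qquad B(a,b)\le\frac1a+\frac1b,\qquad B(a,b)\le\frac1b\ \text{ if }a\ge1.\tag{1.6}$$

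For positive $G,\alpha,\beta\in M_k(\mathcal M)$ define
$$F(\alpha,\beta)=\int\tau\Big[\lambda\log\Big(1+\frac\alpha\lambda+\frac\beta{\lambda^2}\Big)-\alpha\Big]d\nu,\qquad\Phi(G,\beta)=\sup_{\alpha\ge0}\{\tau(\alpha G)+F(\alpha,\beta)\}.$$
Taking $\alpha=0$ shows that $\Phi\ge0$. Also $\Phi(0,0)=0$.

Upper bounds for $\Phi$ come from a dual problem. By a *density* we mean a function
$$P=P_\lambda=\Big(1+\frac a\lambda+\frac b{\lambda^2}\Big)^{-1},\qquad\lambda>0,$$
where $a$ is self-adjoint, $b$ is positive and invertible, and the operator in parentheses is positive and invertible for every $\lambda>0$. Then $P=O(\lambda^2)$ at $0$ and $1-P=O(1/\lambda)$ at infinity. With $\psi(y)=y-1-\log y$, the following integrals therefore converge:
$$g(P)=\int(1-P)\,d\nu,\qquad C(P)=\int P\,\frac{d\nu}\lambda,$$
$$h(P)=\int\lambda\,\tau\psi(P)\,d\nu,\qquad\rho(P)=\int\lambda\,\tau\psi(\max(P,1))\,d\nu.$$
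Here $\max(P,1)$ is defined by functional calculus. We call $P$ *admissible for* $G$ if $g(P)\ge G$.

If $\Lambda\ge\max(\|a\|,\|b\|^{1/2})$, then $P_\lambda\ge1/3$ for $\lambda\ge\Lambda$. Consequently
$$C_y:=\int\frac P{\lambda+y}\,d\nu\ \ge\ \frac c6\,\Lambda^{\sigma-1}\qquad(0\le y\le\Lambda).\tag{1.7}$$
Note that $C_0=C(P)$.

**Lemma 1.1.** *Let $G,\beta\ge0$.*

*(i) If $P$ is admissible for $G$, then $\Phi(G,\beta)\le h(P)-\rho(P)+\tau(\beta C(P))$.*

*(ii) Suppose that $\beta$ is invertible. Then the von Neumann algebra generated by $G$ and $\beta$ contains an element $\alpha$, with $0\le\alpha\le(1+\|G\|)^{1/\sigma}$, such that $P=(1+\alpha/\lambda+\beta/\lambda^2)^{-1}$ is admissible for $G$ and $\Phi(G,\beta)=h(P)+\tau(\beta C(P))$.*

**Proof.** (i) Let $\alpha\ge0$ and $H=1+\alpha/\lambda+\beta/\lambda^2$. Apply (1.1) with $\min(P,1)$ in place of $P$. Since $H\ge1$, we get
$$\tau\log H\le\tau\psi(P)-\tau\psi(\max(P,1))+\tau\big(P(H-1)\big).$$
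Integration gives
$$\tau(\alpha G)+F(\alpha,\beta)\le h(P)-\rho(P)+\tau(\beta C(P))+\tau\big(\alpha(G-g(P))\big),\tag{1.8}$$
and the last term is at most $0$.

(ii) Let $R=(1+\|G\|)^{1/\sigma}$, and consider $\tau(\alpha G)+F(\alpha,\beta)$ on the interval $0\le\alpha\le R$ of the algebra in question. This function is concave. Its gradient is $\Gamma=G-g(P)$, which is bounded on the interval, so the function is $L^2$-continuous. The interval is weakly compact in $L^2$. Hence there is a maximizer $\alpha$, and it satisfies (1.4).

By (1.5),
$$g(P)\ge\int\alpha(\lambda+\alpha)^{-1}d\nu=\alpha^\sigma.$$
Thus $\Gamma_+=e_+\Gamma e_+\le(\|G\|-R^\sigma)e_+\le0$. So $P$ is admissible, and $\tau(\alpha\Gamma)=0$. For this $P$ we have $\rho(P)=0$ and equality in (1.8). Together with (i), this proves (ii). ∎

The next lemma is the source of the constant $1/\sin(\pi/p)$.

**Lemma 1.2.** *For all $G,\beta\ge0$,*
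$$\Phi(G,\beta)\ge2K\,\tau(G^r)+\frac{2\kappa}q\,\tau(\beta^{q/2}).$$

**Proof.** We first show that, for scalars $a,\ell\ge0$,
$$F(a,\ell^2)\ge\frac{2\kappa}q\Big[\ell^q-\Big(\frac a{2s}\Big)^q\Big].\tag{1.9}$$
By continuity we may assume $\ell>0$. The function
$$-\partial_aF(a,\ell^2)=\int\frac{a\lambda+\ell^2}{\lambda^2+a\lambda+\ell^2}\,d\nu$$
is homogeneous of degree $\sigma$ in $(a,\ell)$ and increases with $\ell$. Therefore $a^{-\sigma}\partial_aF$ increases with $a$. In other words, $F$ is a convex function of $a^q$.

If $a=2\ell\cos\varphi$ with $0<\varphi<\pi/2$, then $1+a/\lambda+\ell^2/\lambda^2=|1+\ell e^{i\varphi}/\lambda|^2$, and (1.5) gives
$$F=-\frac2q\,\ell^q\cos q\varphi.$$
Take $\varphi=\pi/(2q)=\pi/2-\pi/p$. At this point $a=2s\ell$ and $F=0$, and the derivative of $F$ with respect to $a^q$ is $-2\kappa/(q(2s)^q)$. Thus (1.9) says that a convex function lies above a tangent line.

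By (1.2) and (1.9), all operators $\alpha,\beta\ge0$ satisfy
$$F(\alpha,\beta)\ge\frac{2\kappa}q\big[\tau(\beta^{q/2})-(2s)^{-q}\tau(\alpha^q)\big].$$
It remains to choose $\alpha=2s(\cos(\pi/p)\,G)^{r-1}$ in the definition of $\Phi$. ∎

## 2. The main result

We keep the notation of section 1. Recall that an $L^p$-bounded martingale $x$ converges in $L^p$ to a limit $x_\infty$.

**Theorem 2.1.** *Let $30\le p<\infty$ and $s=\sin(\pi/p)$. Every $L^p$-bounded martingale $x$ satisfies*
$$\|S_C(x)\|_p^p+\frac12\big\|S_C(x)^2-s^{-2}|x_\infty|^2\big\|_{p/2}^{p/2}\le s^{-p}\|x\|_p^p.\tag{2.1}$$

Applying this to $x$ and $x^*$, and using Example I of section 3, we obtain (0.2).

**Corollary 2.2.** *For $30\le p<\infty$,*
$$\|x\|_{\mathcal H^p}\le\frac1{\sin(\pi/p)}\,\|x\|_p,$$
*and the constant is best possible.*

We now introduce the function on which the proof rests. Let $T$ be a column, let $x$ be an element of a subalgebra $\mathcal N$, and suppose that $T$ is over $\mathcal N$. Later, $x$ will be the current value of the martingale and $T$ the column of its past differences. For a column $L$ of the same size put
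$$J(L)=\Phi(TT^*,LL^*)-2\operatorname{Re}\tau(L^*Tx^*),\qquad U_{\mathcal N}(T,x)=\inf_{L\text{ over }\mathcal N}J(L).$$
For a density $P$ admissible for $TT^*$ put
$$J_P(L)=h(P)+\tau(L^*C(P)L)-2\operatorname{Re}\tau(L^*Tx^*).$$
Lemma 1.1(i) says that
$$J(L)\le J_P(L)-\rho(P).\tag{2.2}$$
We shall also use the abbreviations
$$A=T^*T,\qquad X=s^{-2}x^*x,\qquad W=(X-A)_+.$$

The argument runs as follows. Lemma 2.3 bounds $U$ from below. To bound $U$ from above after one more step of the martingale, we start from an almost optimal pair $(P,L)$, given by Lemma 2.4, and enlarge it by one row, using Lemma 2.5. The resulting change of $J_P(L)$ can be computed exactly. It consists of a negative term and two cross terms, and the cross terms are absorbed with the help of $\rho$ in (2.2).

**Lemma 2.3.** *We have $U_{\mathcal N}(T,x)\ge K\big[\tau(A^r)-\tau(X^r)+\|X-A\|_r^r\big]$.*

**Proof.** By the inequalities of Hölder and Young,
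$$2|\tau(L^*Tx^*)|\le\frac{2\kappa}q\|L\|_q^q+2Ks^{-r}\|Tx^*\|_r^r.$$
Moreover $\|Tx^*\|_r=s\|A^{1/2}X^{1/2}\|_r$ and $\tau((TT^*)^r)=\tau(A^r)$. Lemma 1.2 and the first inequality in (1.3) give
$$J(L)\ge2K\big[\tau(A^r)-\tau(A^{r/2}X^{r/2})\big]=K\big[\tau(A^r)-\tau(X^r)+\|A^{r/2}-X^{r/2}\|_2^2\big].$$
Now use the second inequality in (1.3). ∎

**Lemma 2.4.** *Let $L_0$ be a column over $\mathcal N$. There is a number $R_0$ with the following property. For every $\delta>0$ there are a column $L$ and a density $P=(1+\alpha/\lambda+\beta/\lambda^2)^{-1}$, both over $\mathcal N$, such that $P$ is admissible for $TT^*$ and*
$$0\le\alpha\le R_0,\qquad LL^*\le\beta\le R_0,$$
$$\|C(P)L-Tx^*\|_2\le\delta,\qquad J_P(L)\le J(L_0)+\delta.$$

**Proof.** For $0<\varepsilon\le1$, define $J^\varepsilon$ as $J$, with $LL^*+\varepsilon$ in place of $LL^*$. If $H\ge1$, then
$$\tau\log(H+\varepsilon/\lambda^2)\le\tau\log H+\tau\log(1+\varepsilon/\lambda^2).$$
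Hence $J^\varepsilon(L_0)\le J(L_0)+O(\varepsilon^{q/2})$. Fix $\varepsilon$ so that the error is at most $\delta$.

Given $L_j$, let $P_j$ be the density of Lemma 1.1(ii) for $G=TT^*$ and $\beta=L_jL_j^*+\varepsilon$. Put
$$L_{j+1}=C(P_j)^{-1}Tx^*,\qquad z_j=Tx^*-C(P_j)L_j.$$
By (1.7), $\|L_{j+1}\|\le a(1+\|L_j\|)^{1-\sigma}$, with $a$ independent of $j$ and $\varepsilon$. So the $L_j$ are bounded uniformly in $j$ and $\varepsilon$. This provides $R_0$.

Lemma 1.1 and completion of the square give
$$J^\varepsilon(L_{j+1})\le J_{P_j}(L_{j+1})+\varepsilon\,\tau(C(P_j))=J^\varepsilon(L_j)-\tau\big(z_j^*C(P_j)^{-1}z_j\big).$$
The sequence $J^\varepsilon(L_j)$ is bounded below, because $\Phi\ge0$. Also
$$C(P_j)\le\int(1+\varepsilon/\lambda^2)^{-1}\frac{d\nu}\lambda<\infty.$$
Therefore $\|z_j\|_2\to0$. Since $J_{P_j}(L_j)\le J^\varepsilon(L_j)\le J^\varepsilon(L_0)$, the pair $(P_j,L_j)$ is suitable for large $j$. ∎

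**Lemma 2.5.** *Let $P=(1+\alpha/\lambda+\beta/\lambda^2)^{-1}$ be a density, $\gamma$ a column and $D$ a positive invertible element, all over a subalgebra $\mathcal N'$. There are a column $u$ over $\mathcal N'$ and a positive invertible $\mu\in\mathcal N'$ such that $f=u(\lambda+\mu)^{-1}$ satisfies*
$$\int Pf\,d\nu=\gamma,\qquad D+\int f^*Pf\,d\nu=q\mu^\sigma.\tag{2.3}$$
*Moreover $\|\mu\|$ and $\|u\|_2$ are bounded in terms of $p$ and of upper bounds for $\|\alpha\|,\|\beta\|,\|\gamma\|,\|D\|$.*

**Proof.** Choose $R\ge\max(\|\alpha\|,\|\beta\|^{1/2})$ such that
$$qR^\sigma\ge\|D\|+6c^{-1}R^{-\sigma}\|\gamma\|^2.$$
We maximize
$$2\operatorname{Re}\tau(u^*\gamma)+\tau(\mu D)-\tau(\mu^q)-\int\tau\big(Pu(\lambda+\mu)^{-1}u^*\big)\,d\nu$$
over columns $u$ with entries in $L^2(\mathcal N')$ and over $0\le\mu\le R$ in $\mathcal N'$.

The integrand is the supremum, over bounded columns $v$, of $2\operatorname{Re}\tau(v^*P^{1/2}u)-\tau(v(\lambda+\mu)v^*)$. So our function is concave and upper semicontinuous for the $L^2$-norm. The integral is at least $\tau(u^*C_Ru)$, and $C_R$ is invertible by (1.7). Hence the maximum is attained.

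Varying $u$ gives the first equation in (2.3). It implies $\tau(u^*C_Ru)\le\tau(u^*\gamma)$, so $\|u\|_2\le\|C_R^{-1}\|\,\|\gamma\|_2$. Its solution is $u=\int C_y^{-1}\gamma\,de(y)$, where $e$ is the spectral measure of $\mu$. Since $P=O(\lambda^2)$ at $0$, the function $y\mapsto C_y^{-1}$ is continuously differentiable on $[0,R]$. Thus
$$u=C_R^{-1}\gamma-\int_0^R\frac{d}{dy}(C_y^{-1})\,\gamma\,1_{[0,y]}(\mu)\,dy,$$
and $u$ is bounded.

The gradient in $\mu$ is $\Gamma=D+\int f^*Pf\,d\nu-q\mu^\sigma$, and $\mu$ satisfies (1.4). As $\mu e_-=0$, we have $e_-\Gamma e_-\ge0$, so $\Gamma_-=0$. As $\mu e_+=Re_+$, we have $C_Rue_+=\gamma e_+$, and by (1.7)
$$e_+\Big(\int f^*Pf\,d\nu\Big)e_+\le R^{-1}e_+\gamma^*C_R^{-1}\gamma e_+\le6c^{-1}R^{-\sigma}\|\gamma\|^2e_+.$$
The choice of $R$ gives $\Gamma_+=0$. This proves the second equation in (2.3), which shows in turn that $\mu$ is invertible. ∎

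**Proof of Theorem 2.1.** From now on $p\ge30$, so that
$$\sigma\le\frac1{14},\qquad q\le\frac{15}{14},\qquad s<0.105.$$

**Step 1.** *Reduction to a single step of the martingale.*

Let $\mathcal N\subset\mathcal N'$, and let $T$ and $x$ be over $\mathcal N$. Let $d\in\mathcal N'$ satisfy $\tau(dT^*L)=0$ for every column $L$ over $\mathcal N$, and put $\tilde T=\binom Td$. We claim that
$$U_{\mathcal N'}(\tilde T,x+d)\le U_{\mathcal N}(T,x)+s\sigma\,\tau(dW^{r-1}d^*).\tag{2.4}$$
Let us first derive the theorem from this claim.

Consider a martingale with bounded terms $x_n$. Let $T_n$ be the column $(0,dx_0,\dots,dx_n)$, and let $A_n,X_n,W_n$ correspond to $(T_n,x_n)$. For $n=-1$ take $T_{-1}=0$ and $\mathcal M_{-1}=\mathbb C$, so that $U_{\mathcal M_{-1}}(T_{-1},x_{-1})\le0$. The hypothesis of (2.4) holds at every step. At the first step this is because $T_{-1}=0$.

With $d=dx_n$ we have
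$$X_n-A_n=X_{n-1}-A_{n-1}+s^{-2}(x_{n-1}^*d+d^*x_{n-1})+\kappa^{-2}d^*d.$$
The function $a\mapsto\tau(a_+^r)$ is convex, with gradient $ra_+^{r-1}$, and $\tau(W_{n-1}^{r-1}x_{n-1}^*d)=0$. Hence
$$\tau(W_n^r)-\tau(W_{n-1}^r)\ge r\kappa^{-2}\,\tau(dW_{n-1}^{r-1}d^*).$$
Summing (2.4), we obtain
$$U_{\mathcal M_n}(T_n,x_n)\le\frac{s\sigma\kappa^2}r\,\tau(W_n^r)\le\frac K2\,\|X_n-A_n\|_r^r.$$
The last inequality holds because $s\sigma\kappa<0.01$, while $\cos^r(\pi/p)\ge1-rs^2/2>0.9$. Lemma 2.3 now yields
$$\tau(A_n^r)+\tfrac12\|X_n-A_n\|_r^r\le\tau(X_n^r).$$

All three terms depend continuously on $x_n\in L^p(\mathcal M_n)$, so the inequality holds for every $L^p$-martingale. If the martingale is $L^p$-bounded, then $A_n$ is increasing and bounded in $L^r$, and so converges in $L^r$ to $S_C(x)^2$. Letting $n\to\infty$ gives (2.1).

It remains to prove (2.4).

**Step 2.** *Adding a row.*

Fix a column $L_0$ over $\mathcal N$ and $0<\delta\le1$. Take $P$ and $L$ from Lemma 2.4, and write $C=C(P)$. Apply Lemma 2.5 with
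$$\gamma=Td^*,\qquad D=dd^*+\delta.$$
Both $\|\mu\|$ and $\|u\|_2$ are bounded independently of $\delta$. Put
$$t=\mu(\lambda+\mu)^{-1},\qquad Q=(1-t)^2,$$
$$E=\int f^*Pf\,d\nu,\qquad V=\int\lambda\,\tau(f^*Pf)\,d\nu,\qquad m=\tau(\mu^q).$$
By (2.3),
$$\tau(\mu E)+\tau(\mu dd^*)=qm-\delta\tau(\mu)\le qm.\tag{2.5}$$

Define
$$\tilde P=\begin{pmatrix}1&0\\-f^*&1\end{pmatrix}\begin{pmatrix}P&0\\0&Q\end{pmatrix}\begin{pmatrix}1&-f\\0&1\end{pmatrix}=\begin{pmatrix}P&-Pf\\-f^*P&f^*Pf+Q\end{pmatrix},\qquad\tilde L=\binom{L+u}\mu.$$
Then $\tilde P$ is a density, because
$$\tilde P^{-1}=1+\frac1\lambda\begin{pmatrix}\alpha&u\\u^*&2\mu\end{pmatrix}+\frac1{\lambda^2}\begin{pmatrix}\beta+uu^*&u\mu\\\mu u^*&\mu^2\end{pmatrix}.$$
By (1.5), $\int(1-Q)\,d\nu=q\mu^\sigma$. So (2.3) gives
$$g(\tilde P)=\begin{pmatrix}g(P)&Td^*\\dT^*&dd^*+\delta\end{pmatrix}\ge\tilde T\tilde T^*,$$
and $\tilde P$ is admissible for $\tilde T\tilde T^*$.

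We compute the three terms of $J_{\tilde P}(\tilde L)$, formed with $\tilde T$ and $x+d$. First, $\tau\log\tilde P=\tau\log P+\tau\log Q$, and
$$\lambda\psi(Q)=\mu t(1-t)+2\mu t+2\big[\lambda\log(1+\mu/\lambda)-\mu\big].$$
Hence, by (1.5),
$$h(\tilde P)=h(P)+V+(\sigma+2-2/q)\,m.$$
Next, $u-f\mu=\lambda f$, so $\tilde L^*\tilde P\tilde L=(L+\lambda f)^*P(L+\lambda f)+\mu^2Q$. Therefore
$$\tau(\tilde L^*C(\tilde P)\tilde L)=\tau(L^*CL)+2\operatorname{Re}\tau(L^*\gamma)+V+\sigma m.$$
Finally, $u^*=(\lambda+\mu)f^*$ and (2.3) give $\tau(u^*\gamma)=V+\tau(\mu E)$. With (2.5), this yields
$$\tau\big(\tilde L^*\tilde T(x+d)^*\big)=\tau(L^*Tx^*)+\tau(L^*\gamma)+\tau(u^*Tx^*)+\tau(\mu dx^*)+V+qm-\delta\tau(\mu).$$
When the three formulas are combined, $V$ and $\tau(L^*\gamma)$ cancel, and we find
$$J_{\tilde P}(\tilde L)=J_P(L)-\frac2q\,m-2\operatorname{Re}\big[\tau(u^*Tx^*)+\tau(\mu dx^*)\big]+2\delta\tau(\mu).$$

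By Lemma 2.4, $\tau(u^*Tx^*)=\tau(u^*CL)+O(\delta)$. Using $u^*=(\lambda+\mu)f^*$ again,
$$\tau(u^*CL)=\tau(\gamma^*L)+I,\qquad\text{where }I=\int\tau(\mu f^*PL)\,\frac{d\nu}\lambda.$$
By hypothesis $\tau(\gamma^*L)=\tau(dT^*L)=0$. Thus (2.2) gives
$$U_{\mathcal N'}(\tilde T,x+d)\le J(L_0)-\frac2q\,m-\rho(\tilde P)+2|I|+2|\tau(\mu dx^*)|+O(\delta).\tag{2.6}$$
The next three steps estimate $\rho(\tilde P)$ and the two cross terms by means of $m$ and
$$Z=\int\lambda\,\tau(t^{2/3}f^*Pf)\,d\nu.$$

**Step 3.** *We have $\rho(\tilde P)\ge0.75\,Z-0.36\,m$.*

Let $\theta=\frac34t^{2/3}$, and let $\Theta$ be the block diagonal matrix $0\oplus\theta$. Apply (1.1) with $H=1-\Theta$ and with $\max(\tilde P,1)$ in place of $P$. Since $\max(\tilde P,1)\ge\tilde P$, we get
$$\tau\psi(\max(\tilde P,1))\ge\tau(\Theta\tilde P)+\tau\log(1-\Theta)=\tau(\theta f^*Pf)+\tau\big(\theta Q+\log(1-\theta)\big).$$
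The function $(-y-\log(1-y))/y^2$ increases on $(0,1)$, and $\log4-\frac34<0.64$. As $Q\ge1-2t$, it follows that
$$\theta Q+\log(1-\theta)\ge-\tfrac32t^{5/3}-0.64\,t^{4/3}.$$
For $a>q$, (1.6) gives
$$\int\lambda\,\tau(t^a)\,d\nu\le\frac\sigma{a-q}\,m.$$
The coefficient is at most $3/25$ for $a=5/3$, and at most $3/11$ for $a=4/3$. Since $\frac32\cdot\frac3{25}+0.64\cdot\frac3{11}<0.36$, the assertion follows.

**Step 4.** *We have $2|I|\le0.61\,Z+1.25\,m$.*

Here we use $\alpha\ge0$ and $\beta\ge LL^*$. With a dot denoting the derivative in $\lambda$,
$$\dot P=P\Big(\frac\alpha{\lambda^2}+\frac{2\beta}{\lambda^3}\Big)P\ge\frac2{\lambda^3}\,PLL^*P.\tag{2.7}$$
Let $w=\frac{3c}5\mu^{\sigma-1}t^{5/3}$, so that $-\dot w=c\mu^{\sigma-2}t^{8/3}$. Since $\mu f^*=tu^*$,
$$I=c\int_0^\infty\lambda^{\sigma-2}\,\tau(t\,u^*PL)\,d\lambda.$$
The Cauchy–Schwarz inequality gives $|I|^2\le I_1I_2$, where
$$I_1=\int_0^\infty\frac2{\lambda^3}\,\tau(w\,u^*PLL^*Pu)\,d\lambda,\qquad I_2=\frac{c^2}2\int_0^\infty\lambda^{2\sigma-1}\tau(t^2w^{-1})\,d\lambda.$$

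In $I_1$ we use (2.7) and integrate by parts. There are no boundary terms, because $P$ vanishes at $0$ and $w$ vanishes at infinity. We obtain
$$I_1\le\int_0^\infty\tau(-\dot w\,u^*Pu)\,d\lambda=\int\tau\big(\lambda^{1-\sigma}\mu^\sigma t^{2/3}f^*Pf\big)\,d\nu.$$
Now $\lambda^{1-\sigma}\mu^\sigma\le\lambda+\sigma\mu$ and $t\le1$. So, by (2.5),
$$I_1\le Z+\sigma\tau(\mu E)\le Z+0.08\,m.$$
By (1.6),
$$I_2=\frac{5c}6\,B\Big(2\sigma,\frac13-2\sigma\Big)\,m\le\frac5{12(1-6\sigma)}\,m\le0.73\,m.$$
The assertion follows from $2|I|\le0.61\,I_1+I_2/0.61$.

**Step 5.** *We have $2|\tau(\mu dx^*)|\le0.14\,Z+0.25\,m+s\sigma\,\tau(dW^{r-1}d^*)$.*

Write $\mu=\mu^{q/2}\mu^{(1-\sigma)/2}$. The Cauchy–Schwarz inequality and $x^*x\le s^2(A+W)$ give
$$2|\tau(\mu dx^*)|\le s\big[m+\tau(\mu^{1-\sigma}dAd^*)+\tau(\mu^{1-\sigma}dWd^*)\big].\tag{2.8}$$

We have $dAd^*=\gamma^*\gamma$, and by (2.3)
$$\gamma\mu^{(1-\sigma)/2}=\int\big(Pf\,t^{-1/6}\mu^{1/2}\big)\big(t^{1/6}\mu^{-\sigma/2}\big)\,d\nu.$$
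The square of the second factor has integral
$$cB\Big(\sigma,\frac13-\sigma\Big)\le\frac1{1-3\sigma}\le\frac{14}{11}.$$
Also $P^2\le P$, and $\mu t^{-1/3}=(\lambda+\mu)t^{2/3}\le\lambda t^{2/3}+\mu$. The operator Cauchy–Schwarz inequality therefore gives
$$\tau(\mu^{1-\sigma}dAd^*)\le\frac{14}{11}\int\tau(\mu t^{-1/3}f^*Pf)\,d\nu\le\frac{14}{11}\big(Z+\tau(\mu E)\big).$$

For the last term of (2.8), apply the scalar inequality $a^{1-\sigma}b\le a+\sigma b^{r-1}$ to two commuting operators on $L^2$, namely left multiplication by $\mu$ and right multiplication by $W$. Evaluating at the vector $d$, we find
$$\tau(\mu^{1-\sigma}dWd^*)\le\tau(\mu dd^*)+\sigma\,\tau(dW^{r-1}d^*).$$
By (2.5), the right side of (2.8) is thus at most
$$\frac{14}{11}\,sZ+\frac{26}{11}\,sm+s\sigma\,\tau(dW^{r-1}d^*).$$
Since $s<0.105$, the assertion follows.

**Step 6.** *Conclusion.*

Insert the last three estimates in (2.6). The coefficient of $Z$ is $-0.75+0.61+0.14=0$. The coefficient of $m$ is
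$$-\frac2q+0.36+1.25+0.25\le-\frac{28}{15}+1.86<0.$$
Hence
$$U_{\mathcal N'}(\tilde T,x+d)\le J(L_0)+s\sigma\,\tau(dW^{r-1}d^*)+O(\delta).$$
Let $\delta\to0$, and then take the infimum over $L_0$. This proves (2.4), and with it Theorem 2.1. ∎

**Remarks.** (i) The constant in Corollary 2.2 is attained by no non-zero martingale. Indeed, if $\|S_C(x)\|_p=s^{-1}\|x\|_p$, then (2.1) gives $S_C(x)^2=s^{-2}|x_\infty|^2$. But $S_C(x)^2$ and $|x_\infty|^2$ have the same trace, so $x=0$. The row case follows by taking adjoints.

(ii) Dualizing the map $x\mapsto(dx_n)$ gives a sharp inequality near $p=1$. If $1<p\le30/29$, then every finite sequence $(a_n)$ in $L^p(\mathcal M)$ satisfies
$$\Big\|\sum_n(\mathcal E_n-\mathcal E_{n-1})a_n\Big\|_p\le\frac1{\sin(\pi/p)}\Big\|\Big(\sum_na_n^*a_n\Big)^{1/2}\Big\|_p,$$
where $\mathcal E_{-1}=0$, and the constant is best possible.

## 3. Examples

**I. Matrices.** We show that $\alpha_p\ge1/\sin(\pi/p)$ for all $p\ge2$, which completes the proof of Corollary 2.2. The link with the triangular projection is taken from [JX].

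Let $\mathcal M=M_n(\mathbb C)$ with its normalized trace. For $0\le k\le n$, let $\mathcal M_k$ be spanned by the diagonal matrices and the upper left $k\times k$ corner. For a matrix $x$, let $\Delta x$ be its strictly lower triangular part. The differences of the martingale $(\mathcal E_kx)$ satisfy $e_{kk}\,dx_k=e_{kk}\,\Delta x$ for $k\ge1$. Hence
$$S_C(x)^2\ge\sum_{k=1}^ndx_k^*\,e_{kk}\,dx_k=|\Delta x|^2,$$
and so $\|\Delta x\|_p\le\alpha_p\|x\|_p$.

Let $\varphi$ be a trigonometric polynomial, and let $x$ be the Toeplitz matrix $(\hat\varphi(i-j))$. Then $\Delta x$ is the Toeplitz matrix of $\varphi_+=\sum_{j\ge1}\hat\varphi(j)z^j$. Each of these matrices differs from the corresponding circulant by a matrix whose rank and norm are bounded independently of $n$. Letting $n\to\infty$, we get
$$\|\varphi_+\|_{L^p(\mathbb T)}\le\alpha_p\|\varphi\|_{L^p(\mathbb T)}.$$
Up to multiplication by $z$, the map $\varphi\mapsto\varphi_+$ is the Riesz projection. Its norm is at least $1/\sin(\pi/p)$ by the theorem of Gohberg and Krupnik [GK].

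**II. A commutative martingale.** The next example shows that formula (0.2) does not hold for all $p\ge2$.

**Proposition 3.1.** *Let $p>2$ and $b=(2^p+2)/(2^p-1)$. Then*
$$\alpha_p^2\ge\frac{3+(b-1)^2}{b^2}.$$
*In particular,*
$$\alpha_3^2\ge\frac{39}{25}>\frac1{\sin^2(\pi/3)},\qquad\alpha_4^2\ge\frac{19}9>\frac1{\sin^2(\pi/4)}.$$

**Proof.** Start from $x_0=1$. As long as the process has not stopped, it moves from $y$ to $-2y$ with probability $2^{-p}$; otherwise it moves to $by$ and stops. The choice of $b$ makes this a martingale. We run it for $n$ steps.

For $0\le k<n$, the process stops at step $k+1$ with probability $2^{-pk}(1-2^{-p})$. On this event
$$|x_n|=2^kb,\qquad S_C(x)^2=\big(3+(b-1)^2\big)4^k-2.$$
The event that it has not stopped after $n$ steps contributes a bounded amount to both $p$-th moments. Thus, as $n\to\infty$,
$$\frac1n\|x_n\|_p^p\to(1-2^{-p})\,b^p,\qquad\frac1n\|S_C(x)\|_p^p\to(1-2^{-p})\big(3+(b-1)^2\big)^{p/2}.$$
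Taking the quotient proves the proposition. ∎

## References

[Bu1] D. L. Burkholder, Distribution function inequalities for martingales, Ann. Probab. 1 (1973), 19–42.

[Bu2] D. L. Burkholder, Boundary value problems and sharp inequalities for martingale transforms, Ann. Probab. 12 (1984), 647–702.

[FK] T. Fack, H. Kosaki, Generalized $s$-numbers of $\tau$-measurable operators, Pacific J. Math. 123 (1986), 269–300.

[FuK] B. Fuglede, R. V. Kadison, Determinant theory in finite factors, Ann. of Math. 55 (1952), 520–530.

[G] T. T. Georgiou, Relative entropy and the multi-variable multi-dimensional moment problem, arXiv:math/0506124.

[GK] I. Gohberg, N. Krupnik, Norm of the Hilbert transformation in the $L_p$ space, Funct. Anal. Appl. 2 (1968), 180–181.

[HV] B. Hollenbeck, I. E. Verbitsky, Best constants for the Riesz projection, J. Funct. Anal. 175 (2000), 370–392.

[JOW] Y. Jiao, A. Osękowski, L. Wu, Noncommutative good-$\lambda$ inequalities, arXiv:1805.07057.

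[JOWZ] Y. Jiao, A. Osękowski, L. Wu, Y. Zuo, Best constants in noncommutative Burkholder inequalities, arXiv:2609.30600.

[JX] M. Junge, Q. Xu, On the best constants in some non-commutative martingale inequalities, Bull. London Math. Soc. 37 (2005), 243–253.

[K] H. Kosaki, An inequality of Araki–Lieb–Thirring (von Neumann algebra case), Proc. Amer. Math. Soc. 114 (1992), 477–481.

[L] Z. Long, Sharp noncommutative Hilbert and Riesz inequalities: classification and spectral corrections, arXiv:2610.10158.

[P] S. K. Pichorides, On the best values of the constants in the theorems of M. Riesz, Zygmund and Kolmogorov, Studia Math. 44 (1972), 165–179.

[PX] G. Pisier, Q. Xu, Non-commutative martingale inequalities, Comm. Math. Phys. 189 (1997), 667–698.

[Ra] N. Randrianantoanina, Non-commutative martingale transforms, J. Funct. Anal. 194 (2002), 181–212.

[Ri] É. Ricard, Hölder estimates for the noncommutative Mazur maps, Arch. Math. 104 (2015), 37–45.

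[SZ] F. Sukochev, D. Zhou, Noncommutative sharp dual Doob inequalities, J. Operator Theory 94 (2025), 445–455.

[V] I. E. Verbitsky, Estimate of the norm of a function in a Hardy space in terms of the norms of its real and imaginary parts, Amer. Math. Soc. Transl. (2) 124 (1984), 11–15.
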